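\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\XX}{\mathscr X}
\newcommand{\haar}{\mathfrak m}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\Lam}{\Lambda}
\newcommand{\vre}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}

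\begin{document}

\title[Approximation vectors of multiples]{Approximation vectors of multiples,
and rigidity of the singular adelic flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\theta\in\R^d$ be any badly approximable vector, or more generally any
vector whose diagonal trajectory has no escape of mass. We show that for most
friable integers $m$, the best approximations of $m\theta$ obey, up to an
arbitrarily small error, the limit law found by Shapira and Weiss for Lebesgue
a.e.\ vector. For every $\theta\in\R^d$, we show that the approximation
constants of $m\theta$ tend to zero along a set of logarithmic density one.
Both results come from a rigidity theorem which has no entropy hypothesis. A
special case is that Haar measure is the only probability measure on the adelic
space of lattices which is invariant under the flow
$\diag(e^t,\dots,e^t,e^{-dt})$ and under the operators that multiply $\theta$ by
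integers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec: intro}

This paper is about the statistics of the rational approximations to the
multiples of a single, prescribed vector. We first fix the notation needed for
the statements.

Let $d\ge1$ and $n=d+1$. We regard $\R^d$ as the hyperplane of $\R^n$ on which
the last coordinate vanishes, and fix a norm $\|\cdot\|$ on it. The distance from
$\mathbf y\in\R^d$ to $\Z^d$ is written $\langle\mathbf y\rangle$. A pair
$(\mathbf p,q)\in\Z^d\times\N$ is a \emph{best approximation} of
$\theta\in\R^d\smallsetminus\Q^d$ if
$\|q\theta-\mathbf p\|=\langle q\theta\rangle<\langle q'\theta\rangle$ for
$0<q'<q$. List these pairs as $\mathbf v_k=(\mathbf p_k,q_k)$, by increasing
denominator.

Let $\XX_d$ be the space of lattices of covolume one in $\R^d$. Write $[\Lam]$ for
the rescaling of a lattice to covolume one, $\pi^{\mathbf v}$ for the projection
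$\R^n\to\R^d$ along $\mathbf v$, and $\widehat\Z$ for the profinite completion of
$\Z$. Following Shapira and Weiss \cite{SW}, attach to $\mathbf v_k$ the triple
\begin{equation}\label{eq: triple}
\Xi_k(\theta)=\bigl([\pi^{\mathbf v_k}(\Z^n)],\ q_k^{1/d}(\mathbf p_k-q_k\theta),\
\mathbf v_k\bigr)\in\XX_d\times\R^d\times\widehat\Z^n .
\end{equation}
Let $N(\theta,Q)$ be the number of $k$ with $q_k\le Q$, and let $\mu_{\theta,Q}$ be
the average of the Dirac masses at the corresponding triples. By
\cite[Thm.~1.1 and Cor.~3.1]{SW} there are a probability measure
$\mu_{\rm best}$ and a constant $\kappa>0$ such that, for Lebesgue a.e.\ $\theta$,
\begin{equation}\label{eq: typical}
\mu_{\theta,Q}\to\mu_{\rm best}\quad\text{and}\quad
\frac{N(\theta,Q)}{\log Q}\to\kappa\qquad(Q\to\infty).
\end{equation}
This \emph{typical law} contains the theorems of L\'evy--Khintchine and
Doeblin--Lenstra and their analogues in higher dimension. It gives no information
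about any particular $\theta$. It fails for every \emph{badly approximable}
$\theta$, that is, whenever
\[
c(\theta)=\liminf_{q\to\infty}q^{1/d}\langle q\theta\rangle
\]
is positive. Our main result is that it reappears when we pass to the multiples
of such a vector.

Put
\[
a_t=\diag(e^t,\dots,e^t,e^{-dt}),\qquad
u(b)=\begin{pmatrix}I_d&b\\0&1\end{pmatrix},\qquad \Lam_\theta=u(-\theta)\Z^n .
\]
We say that $\theta$ has \emph{no escape of mass} if the measures
$\frac1T\int_0^T\delta_{a_t\Lam_\theta}\,dt$, $T\ge1$, form a tight family on
$\XX_n$. All badly approximable vectors have this property \cite{Dani}.

For $0<\sigma\le1$ and $y\ge2$, let $P_y$ be the probability measure on the
\emph{$y$-friable} integers, those with no prime factor larger than $y$, given by
\[
P_y(m)=m^{-\sigma}\prod_{p\le y}(1-p^{-\sigma}).
\]

\begin{theorem}\label{thm: best}
Let $\theta\in\R^d$ have no escape of mass, and let $0<\sigma<1$. For every
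bounded continuous $f$ on $\XX_d\times\R^d\times\widehat\Z^n$ and every $\vre>0$,
\[
\lim_{y\to\infty}\ \limsup_{Q\to\infty}\ P_y\Bigl\{m:\
\bigl|\mu_{m\theta,Q}(f)-\mu_{\rm best}(f)\bigr|+
\Bigl|\frac{N(m\theta,Q)}{\log Q}-\kappa\Bigr|>\vre\Bigr\}=0 .
\]
\end{theorem}

The second result needs no assumption on $\theta$, and concerns almost all
integers.

\begin{theorem}\label{thm: constants}
For every $\theta\in\R^d$ and every $\vre>0$, the set
$\{m\in\N: c(m\theta)>\vre\}$ has logarithmic density zero. In particular
$\inf_m c(m\theta)=0$.
\end{theorem}

\begin{remarks}\label{rem: scope}
\begin{enumerate}
\item In Theorem \ref{thm: best} the limit in $Q$ is taken first. The statement
therefore concerns the infinite tail of the sequence of best approximations of
$m\theta$, and cannot be seen from the distribution of $m\theta$ modulo one.
\item The set of good multipliers may depend on $Q$, since the statistics of
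$m\theta$ need not converge. If they converge for every $m$, then the limit laws
tend to the typical law in $P_y$-probability.
\item The value $\sigma=1$ corresponds to logarithmic density. Our rigidity
theorem covers it, but our proof of non-escape of mass does not. We do not know
whether Theorem \ref{thm: best} holds for $\sigma=1$. We also do not treat the
$\vre$-approximations of \cite{SW}, whose counting function is unbounded.
\end{enumerate}
\end{remarks}

\subsection{Outline of method and structure of the paper}
Multiplication of $\theta$ by $m$ is induced by a homeomorphism $H_m$ of the adelic
space of lattices, which commutes with all of $\SL_n(\R)$. In \S\ref{sec: adelic} we
state our main dynamical result, which describes the limits of averages of the
$H_m$ applied to $a_t$-invariant measures. In \S\ref{sec: prior} we compare it with
earlier work, and \S\ref{sec: prelims} contains preliminaries.

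The proof has three parts. In \S\ref{sec: tubes} we show that the translates $H_mx$
of \emph{any} point $x$ cannot concentrate on a few thin tubes around orbits of the
centralizer of $\{a_t\}$. The reason is that the rational matrices producing such
a concentration generate a number field, and many primes have no factor of degree
one in that field.

In \S\ref{sec: rigidity} we apply this bound to each ergodic component of the limit
measure for the operators $H_m$. It forces a typical component to contain two
points on the same orbit of $\{u(b)\}$. Since $u(b)$ commutes with the $H_m$, the
component is then invariant under a unipotent element, and Ratner's theorem
identifies it. No shearing argument is involved, so the large centralizer of
$\{a_t\}$ causes no difficulty.

In \S\ref{sec: escape} we rule out escape of mass when $\sigma<1$. In
\S\ref{sec: concluding} we return to approximation vectors.

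\section{A strengthening: rigidity on the adelic space}\label{sec: adelic}

Let $X=\SL_n(\A)/\SL_n(\Q)$, where $\A=\R\times\A_f$ is the ring of adeles. Let
$\haar$ be the Haar probability measure on $X$, and let $\pi:X\to\XX_n$ be the
natural projection, which has compact fibers. Let $\widetilde\Lam_\theta\in X$ be the
coset of $(u(-\theta),e)$, and put
\[
\lambda_{\theta,T}=\frac1T\int_0^T\delta_{a_t\widetilde\Lam_\theta}\,dt .
\]
For $m\in\N$ let $D_m=\diag(1,\dots,1,m)$, and define
\[
H_m\bigl((g_\infty,g_f)\SL_n(\Q)\bigr)=
\bigl(m^{-1/n}g_\infty D_m,\ D_m^{-1}g_fD_m\bigr)\SL_n(\Q).
\]
This is well defined because $D_m$ normalizes $\SL_n(\Q)$. The $H_m$ are
homeomorphisms, they satisfy $H_mH_{m'}=H_{mm'}$, and they commute with
$\SL_n(\R)$. Since $u(-\theta)D_m=D_mu(-m\theta)$, we have
\begin{equation}\label{eq: multiple}
H_m\widetilde\Lam_\theta=a_{-(\log m)/n}\,\widetilde\Lam_{m\theta}.
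\end{equation}
For a measure $\mu$ on $X$, put $\cH_y\mu=\sum_mP_y(m)\,H_m\mu$. Convergence of
measures is called \emph{vague} when it is tested on $C_c(X)$, and \emph{weak} when
it is tested on bounded continuous functions.

\begin{theorem}\label{thm: rigidity}
Let $0<\sigma\le1$, let $y_j\to\infty$, and let $\mu_j$ be $a_t$-invariant measures
on $X$ of mass at most one.
\begin{enumerate}[(a)]
\item Every vague accumulation point of $\cH_{y_j}\mu_j$ is a scalar multiple of
$\haar$.
\item If $\sigma<1$ and the $\mu_j$ form a tight family of probability measures,
then $\cH_{y_j}\mu_j\to\haar$ weakly.
\end{enumerate}
\end{theorem}

Taking a constant sequence in (a) gives the following.

\begin{corollary}\label{cor: unique}
The only probability measure on $X$ which is invariant under $\{a_t\}$ and all the
$H_m$ is $\haar$.
\end{corollary}

Theorems \ref{thm: best} and \ref{thm: constants} will be deduced from the next
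statement. Its first part says that for every $\theta$, the trajectories of almost
all multiples equidistribute, up to a possible loss of mass.

\begin{theorem}\label{thm: orbits}
We have
\begin{equation}\label{eq: orbits}
\lim_{y\to\infty}\ \limsup_{T\to\infty}\ \sum_mP_y(m)\,
\bigl|\lambda_{m\theta,T}(\Phi)-\haar(\Phi)\bigr|=0
\end{equation}
in each of the following cases.
\begin{enumerate}[(a)]
\item $0<\sigma\le1$, the vector $\theta\in\R^d$ is arbitrary, $\Phi\in C_c(X)$, and
$\haar(\Phi)=0$.
\item $0<\sigma<1$, the vector $\theta$ has no escape of mass, and $\Phi$ is a bounded
Borel function which is continuous $\haar$-a.e.
\end{enumerate}
\end{theorem}

The hypothesis on $\theta$ in (b) cannot be dropped. By \eqref{eq: multiple}, any
mass lost by $\theta$ along a sequence of times is also lost by each of its
multiples.

\section{Consequences, and prior work}\label{sec: prior}

\subsection{Multiples of a real number}
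Einsiedler, Fishman and Shapira \cite[Thm.~1.11]{EFS} proved Boshernitzan's
conjecture that $\inf_mc(m\alpha)=0$ for every real $\alpha$. Badziahin, Bugeaud,
Einsiedler and Kleinbock \cite[Problem~3.2]{BBEK} asked whether $c(m\alpha)\to0$.
Theorem \ref{thm: constants} gives this along a set of logarithmic density one.

Aka and Shapira \cite{AS} showed that, for quadratic $\alpha$, the continued
fraction statistics of $m\alpha$ approach the Gauss--Kuzmin law when $m\to\infty$ is
composed of a fixed finite set of primes. Aka and Gonen Cohen \cite{AG} recently
proved equidistribution results for Hecke neighbours under an assumption of
positive entropy. Our results assume neither periodicity nor entropy. For
\emph{every} $\alpha$ with bounded partial quotients, the frequency of any given
block in the continued fraction of $m\alpha$ tends to its Gauss--Kuzmin value, in
the sense of Theorem \ref{thm: best}; see Remark \ref{rem: blocks}.

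\subsection{Multiples of a vector}
The typical law \eqref{eq: typical} is due to Shapira and Weiss, who built on work
of Cheung and Chevallier \cite{CC}. For $d\ge2$, the earlier results on multiples
that we know of concern algebraic vectors. Bugeaud \cite{Bu} bounded $c(m\theta)$
for $\theta=(\alpha,\dots,\alpha^d)$ with $\alpha$ of degree $n$. Shapira and Zheng
\cite{SZ} treated bases of totally real fields whose coordinates are multiplied by
widely separated powers of one integer, and obtained convergence to the typical
law. Those proofs rest on the presence of a compact torus orbit.

As far as we know, even the equality $\inf_mc(m\theta)=0$ was not known for general
$\theta$ when $d\ge2$.

\subsection{Measure rigidity}
For $n=2$, Corollary \ref{cor: unique} is essentially Lindenstrauss's adelic theorem
\cite{L2}, which was proved by combining \cite{BL} with the low entropy method
\cite{L1}. Einsiedler and Fish \cite{EF} proved a related statement on the circle.
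For $n\ge3$, the classification in \cite{EKL} requires positive entropy and
invariance under the full diagonal group. In our setting only one singular
direction is available at each place.

Several ideas in the proof are borrowed. Bounding the mass of tubes by showing that
Hecke returns commute is the method of Bourgain and Lindenstrauss \cite{BL}.
Obtaining unipotent invariance from ergodic components of a commuting action goes
back to Katok and Spatzier \cite{KS}. The use of Poincar\'e recurrence in
\S\ref{subsec: end} is as in Mozes \cite{Mo}. The height function of
\S\ref{sec: escape} is modelled on those of Eskin and Margulis \cite{EM} and of
Benoist and Quint \cite{BQ}.

\section{Preliminaries}\label{sec: prelims}

We write $|\cdot|$ for the Euclidean norm and for the associated operator norm.
Let $e_n$ be the last standard basis vector, and let $\Pi$ be the orthogonal
projection onto $\R e_n$. Unless we say otherwise, implied constants depend only on
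$n$ and $\sigma$.

\subsection{Lattices}
By strong approximation, each $x\in X$ has a representative $(g_\infty,g_f)$ with
$g_f\in\SL_n(\widehat\Z)$. Then $\Lam=\pi(x)=g_\infty\Z^n$, and the formula
$\iota_x(g_\infty w)=g_fw$ defines a homomorphism $\iota_x:\Lam\to\widehat\Z^n$. Let
$\ell_x$ be its last coordinate. For $g\in\SL_n(\R)$ we have
$\iota_{gx}(gv)=\iota_x(v)$. The sublattice
\[
\Lam_m=\{v\in\Lam:\ m\mid\ell_x(v)\}
\]
has index $m$ in $\Lam$, and the definition of $H_m$ gives
\begin{equation}\label{eq: sublattice}
\pi(H_mx)=m^{-1/n}\Lam_m .
\end{equation}
A subspace of $\R^n$ or of $M_n(\R)$, or a single matrix, is called
\emph{$\Lam$-rational} if it is defined over $\Q$ in a basis of $\Lam$. This notion
does not change when $x$ is replaced by $H_mx$.

\subsection{Random multipliers}\label{subsec: poisson}
Under $P_y$ the exponents $v_p(m)$, $p\le y$, are independent and geometrically
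distributed. With $r=p^{-\sigma}$, the identity
\[
\frac{1-r}{1-rs}=\exp\sum_{j\ge1}\frac{r^j}{j}(s^j-1)
\]
shows that $v_p(m)$ is distributed as $\sum_jjN_{p,j}$, where the $N_{p,j}$ are
independent Poisson variables of mean $r^j/j$. So we may write $m=m^\flat m^\sharp$
with independent factors, where $m^\sharp=\prod_pp^{N_{p,1}}$ and
\begin{equation}\label{eq: flat}
\mathbb E\log m^\flat\ll y^{\max(0,1-2\sigma)}\log y .
\end{equation}

By a \emph{random prime} from a finite set $I$ we mean one chosen with probability
proportional to $p^{-\sigma}$. The part of $m^\sharp$ supported on $I$ is a product of
independent random primes from $I$. Their number is an independent Poisson variable
of mean $\sum_{p\in I}p^{-\sigma}$. Parts corresponding to disjoint sets are
independent.

\subsection{Primes with no factor of degree one}
Let $F\ne\Q$ be a number field, with discriminant $D_F$. Call a rational prime
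\emph{rootless for $F$} if no prime of $F$ above it has residue degree one. The Galois
group $G$ of the Galois closure $\widetilde F$ acts transitively on the embeddings of
$F$. By Jordan's theorem, some conjugacy class $C\subset G$ acts without fixed
points. Unramified primes with Frobenius class $C$ are rootless, so the rootless
primes have positive lower density. We need a version of this which is uniform in
$F$.

\begin{lemma}\label{lem: chebotarev}
There are $K=K(n)\ge1$ and an unbounded set $\mathcal Q\subset\R_+$ with the following
property. If $Q\in\mathcal Q$, if $F$ has degree $n$ and $|D_F|\le Q$, and if $z\ge Q^K$,
then a proportion at least $1/(2\cdot n!)$ of the primes in $(z,2z]$ are rootless
for $F$.
\end{lemma}

\begin{proof}
We have $|D_{\widetilde F}|\le Q^{C_0}$ with $C_0=C_0(n)$. The Landau--Page theorem
\cite[Ch.~14]{Dav} provides $c_0\in(0,1/(4C_0))$ such that, for each $Q\ge2$, the
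$L$-functions of the real primitive characters of conductor at most $Q^{C_0}$ have
among them at most one zero in $[1-c_0/\log Q,1)$. Call $Q$ good if they have none
in $(1-c_0/\log Q,1)$. If $Q$ is not good and $\beta$ is the zero, then
$e^{c_0/(1-\beta)}>Q$ is good. So there are arbitrarily large good $Q$.

By a theorem of Stark \cite{St}, a real zero of $\zeta_{\widetilde F}$ in
$[1-1/(4\log|D_{\widetilde F}|),1)$ is a zero of the zeta function of a quadratic
subfield. Hence for good $Q$ every real zero $\beta<1$ of $\zeta_{\widetilde F}$
satisfies $1-\beta\ge c_0/\log Q$.

Let $\pi_C(z)$ count the primes up to $z$ with Frobenius class $C$. Thorner and Zaman
\cite[Thm.~1.1]{TZ} prove that for $z\ge Q^{O(1)}$,
\[
\pi_C(z)=\frac{|C|}{|G|}\bigl(\operatorname{Li}(z)-\vartheta\operatorname{Li}(z^\beta)\bigr)
\Bigl(1+O\bigl(e^{-c_1\log z/\log Q}+e^{-c_1\sqrt{\log z}}\bigr)\Bigr).
\]
Here $c_1=c_1(n)>0$, $|\vartheta|\le1$, and $\beta$ is the exceptional real zero; we
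have $\vartheta=0$ if there is none. If $K$ is large and $Q$ is large and good, then for
all $z\ge Q^K$ the ratio of $\pi_C(z)$ to $\frac{|C|}{|G|}\operatorname{Li}(z)$ lies in
$[0.9,1.1]$. The lemma follows.
\end{proof}

\section{Translates do not concentrate on tubes}\label{sec: tubes}

For $T>0$ let
\[
\mathcal G_T=\{g\in\SL_n(\R):\ |g|<2,\ |g^{-1}|<2,\ |g\Pi-\Pi g|<e^{-T}\}.
\]
The \emph{$T$-tube} centered at $\Lam_0\in\XX_n$ is the open set
$\pi^{-1}(\mathcal G_T\Lam_0)\subset X$. Given a compact set $\cK\subset\XX_n$, we call this
tube \emph{$\cK$-regular} if both $\Lam_0$ and $a_{T/(2n^2)}\Lam_0$ lie in $\cK$.

\begin{lemma}\label{lem: liouville}
Let $T$ be large in terms of $\cK$, and let $\Delta$ be the lattice of a point in a
$\cK$-regular $T$-tube. If $\delta\in M_n(\R)$ satisfies
\[
\delta\Delta\subset\Delta,\qquad|\delta|\le e^{T/(4n^2)},\qquad|\delta e_n|\le e^{-T/(2n)},
\]
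then $\delta=0$.
\end{lemma}

\begin{proof}
Put $t=T/(2n^2)$. For $g\in\mathcal G_T$ the matrix $a_tga_{-t}$ is bounded. So $\Delta$ and
$a_t\Delta$ lie in a compact set depending only on $\cK$. Thus the dual lattice
$\Delta^*$ has a basis of bounded vectors, and the nonzero vectors of
$(a_t\Delta)^*=a_{-t}\Delta^*$ are bounded away from zero.

Let $w$ belong to this basis, and put $w'=\delta^{\rm t}w\in\Delta^*$. Then
$|w'|\ll_\cK e^{T/(4n^2)}$, and the last coordinate of $w'$ is $O_\cK(e^{-T/(2n)})$. Hence
\[
|a_{-t}w'|\ll_\cK e^{-t+T/(4n^2)}+e^{dt-T/(2n)}\ll e^{-T/(4n^2)} .
\]
Therefore $w'=0$ for each basis vector $w$, and so $\delta=0$.
\end{proof}

\begin{proposition}\label{prop: tubes}
Let $0<\sigma\le1$. There are $c>0$ and an unbounded set $\mathscr T\subset\R_+$ such that
the following holds for every compact $\cK\subset\XX_n$ and every sufficiently large
$T\in\mathscr T$. If $\cU$ is a union of at most $e^{cT}$ $\cK$-regular $T$-tubes, then
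\[
\cH_y\delta_x(\cU)\le\tfrac12\qquad\text{for all $x\in X$ and all $y\ge e^T$.}
\]
\end{proposition}

\begin{proof}
\emph{Step 1: parameters.} Choose $k$ with $(1-1/(4\cdot n!))^k\le\frac18$. Choose
$A\ge e^2$ so that a Poisson variable of mean at least $\frac12\log A$ is smaller than
$k$ with probability at most $\frac1{16}$.

Let $K$ and $\mathcal Q$ be as in Lemma \ref{lem: chebotarev}. For $Q\in\mathcal Q$ define $L$ by
$Q=L^{An^2}$. Let $I_1$ be the set of primes in $(L,L^A]$. Let $I_2$ be the set of primes
in $(Q^K,2^jQ^K]$, where $j$ is minimal with $2^jQ^K\ge Q^{KA}$. These sets are disjoint.
By Mertens' theorem, for large $Q$ we have
\[
\sum_{p\in I_i}p^{-\sigma}\ge\tfrac12\log A\ge1\qquad(i=1,2).
\]
In particular, a random prime from either set takes any given value with probability
at most $L^{-\sigma}$.

Let $\mathcal M$ be the set of products $pq_1\cdots q_k$ with $p\in I_1$ and $q_i\in I_2$, and
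let $M=\max\mathcal M$. Then $\log M\ll\log L$. Put $T=\eta^{-1}\log L$, where $\eta=\eta(n)>0$
is so small that each quantity $M^{O(1)}$ below is at most $e^{T/(4n^2)}$. Let $\mathscr T$ be
the set of these $T$, and let $c=\eta\sigma/2$. Then $e^{cT}L^{-\sigma}=L^{-\sigma/2}$.

Let $m$ have law $P_y$. By \S\ref{subsec: poisson}, outside an event of probability at most
$\frac18$ the number $m^\sharp$ has at least one prime factor from $I_1$ and at least $k$
from $I_2$, counted with multiplicity. Conditionally on this, $m=m_0pq_1\cdots q_k$, where
$p\in I_1$ and $q_i\in I_2$ are random primes and all the factors are independent. We may
replace $x$ by $H_{m_0}x$. So it suffices to prove that, uniformly in $x$,
\begin{equation}\label{eq: goal}
\Pr\bigl(H_{pq_1\cdots q_k}x\in\cU\bigr)\le\tfrac18+kL^{-\sigma/2}.
\end{equation}

\emph{Step 2: returns.} Let $\Lam=\pi(x)$. Suppose that $m,m'\in\mathcal M$, and that $H_mx$ and
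$H_{m'}x$ lie in the same tube of $\cU$, with center $\Lam_0$. By \eqref{eq: sublattice} there
are $g,g'\in\mathcal G_T$ with $m^{-1/n}\Lam_m=g\Lam_0$ and $m'^{-1/n}\Lam_{m'}=g'\Lam_0$. We call
\[
\gamma=(m'/m)^{1/n}g'g^{-1}
\]
a \emph{return} from $m$ to $m'$. With $\chi(\gamma)$ denoting its lower right entry,
\begin{equation}\label{eq: return}
\gamma\Lam_m=\Lam_{m'},\quad \det\gamma=\frac{m'}m,\quad
|\gamma|\le4\Bigl(\frac{m'}m\Bigr)^{1/n},\quad
\gamma e_n=\chi(\gamma)e_n+O(Me^{-T}).
\end{equation}

We may assume that $H_{m''}x\in\cU$ for some $m''\in\mathcal M$. Since
$r\Lam\subset\Lam_r\subset\Lam$ for all $r$, the matrix $mm''\gamma$ maps $\Lam_{m''}$ into itself.
We clear denominators and apply Lemma \ref{lem: liouville} to $\pi(H_{m''}x)$. This gives:
\begin{itemize}
\item[($*$)] Let $\delta$ be a polynomial of degree at most $n$ in one or two returns, with
integer coefficients of size $M^{O(1)}$. If $|\delta e_n|\le M^{O(1)}e^{-T/n}$, then $\delta=0$.
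\end{itemize}
By \eqref{eq: return}, this applies to $\gamma\gamma'-\gamma'\gamma$. So \emph{any two returns
commute}.

\emph{Step 3: the number field.} Suppose that $\gamma$ is a return from $pr$ to $p'r$, where
$p\ne p'$ are primes. Since $p\Lam_r\subset\Lam_{pr}$, the matrix $\beta=p\gamma$ maps $\Lam_r$
into itself. Also $\det\beta=p^{n-1}p'$ and $|\beta|\le4\max(p,p')$.

Write the characteristic polynomial of $\beta$ as $f_1\cdots f_s$, with $f_i\in\Z[Y]$ monic
and irreducible. The $f_i$ have coefficients of size $M^{O(1)}$. Applying
$\prod_if_i(\beta)=0$ to $e_n$ gives
\[
\prod_i|f_i(p\chi(\gamma))|\le M^{O(1)}e^{-T}.
\]
So $|f_i(\beta)e_n|\le M^{O(1)}e^{-T/n}$ for some $i$, and $f_i(\beta)=0$ by ($*$). The
characteristic polynomial is then $f_i^s$, and $\det\beta$ is an $s$-th power up to sign.
As $p'$ divides $\det\beta$ exactly once, $s=1$.

Thus $F=\Q[\gamma]$ is a field of degree $n$. It contains the algebraic integer $\beta$, whose
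norm is divisible by $p'$ exactly once. So \emph{$p'$ is not rootless for $F$}. The field $F$
is its own centralizer in $\End(\Q\Lam)$, so by Step 2 all returns of this kind generate
the same field. If $p,p'\in I_1$, then the conjugates of $\beta$ are at most $4L^A$ in
absolute value, and
\[
|D_F|\le(8L^A)^{n(n-1)}\le Q .
\]

\emph{Step 4: counting.} Suppose first that there is no return from $pq_1\cdots q_k$ to
$p'q_1\cdots q_k$ with distinct $p,p'\in I_1$. Then, for fixed $q_1,\dots,q_k$, each tube
accounts for at most one value of $p$. The probability in \eqref{eq: goal} is at most
$e^{cT}L^{-\sigma}=L^{-\sigma/2}$.

Otherwise Step 3 gives a field $F$ with $|D_F|\le Q$. By Lemma \ref{lem: chebotarev}, a random
prime from $I_2$ is rootless for $F$ with probability at least $1/(4\cdot n!)$. So the
probability that no $q_i$ is rootless is at most $\frac18$. Now fix $i$ and all the primes
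other than $q_i$. By Step 3, each tube accounts for at most one rootless value of $q_i$.
Summing over the tubes and over $i$ proves \eqref{eq: goal}.
\end{proof}

\section{Identifying the limit measures}\label{sec: rigidity}

In this section we prove Theorem \ref{thm: rigidity}(a). Passing to a subsequence, we assume
that $\cH_{y_j}\mu_j$ converges vaguely to a nonzero measure $\nu$.

\subsection{The components}
We keep a record of the multiplier in the compact space
$\Omega=\prod_p\{0,1,\dots,\infty\}$. The group $\SL_n(\R)$ acts on $X\times\Omega$ through the
first factor. Let $\widetilde\nu_j$ be the image of $\mu_j\otimes P_{y_j}$ under
\[
(x,m)\mapsto\bigl(H_mx,(v_p(m))_p\bigr).
\]
Along a further subsequence, $\widetilde\nu_j$ converges vaguely to an $a_t$-invariant measure
$\widetilde\nu$ on $X\times\Omega$ which projects to $\nu$. We rescale $\nu$ and $\widetilde\nu$ to be
probability measures.

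For $z\ge2$ put
\[
m_z(\omega)=\prod_{p\le z}p^{\omega_p},\qquad
R_z(x,\omega)=\bigl(H_{m_z(\omega)}^{-1}x,\ (\omega_p)_{p>z}\bigr).
\]
Under $\widetilde\nu$, the number $m_z$ is finite, has law $P_z$, and is independent of $R_z$.
To see this, let $S_m$ be the inverse of $R_z$ on $\{m_z=m\}$, which is a proper continuous
map. For $y_j\ge z$ we have $\widetilde\nu_j=\sum_mP_z(m)\,S_m\rho_j$ for some measure $\rho_j$ of
mass at most one. This form is preserved on passing to a vague limit.

It follows that the conditional law of $x$ given $R_z$ is
\[
\Psi_z(x,\omega)=\cH_z\delta_{x'},\qquad\text{where }x'=H_{m_z(\omega)}^{-1}x .
\]
The $\sigma$-algebras generated by the $R_z$ decrease as $z$ increases. By the reverse
martingale theorem, $\Psi_z$ converges weakly a.e.\ to the conditional law of $x$ given
their intersection. Define $\Psi=\lim_z\Psi_z$ at all points where the limit exists and is a
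probability measure. We call the values of $\Psi$ \emph{components}. They have three
properties.
\begin{enumerate}[(C1)]
\item The conditional law of $x$ given $\Psi$ is $\Psi$.
\item The domain of $\Psi$ is $\SL_n(\R)$-invariant, and $\Psi(gx,\omega)=g\Psi(x,\omega)$ for all
$g\in\SL_n(\R)$.
\item Every component $\lambda$ satisfies $\lambda(\cU)\le\frac12$ for the sets $\cU$ of
Proposition \ref{prop: tubes}.
\end{enumerate}
Property (C2) holds because $\SL_n(\R)$ commutes with the $H_m$. Property (C3) holds because
$\cU$ is open.

\subsection{Invariance under a unipotent element}
For a measure $\lambda$ on $X$, let
\[
S(\lambda)=\{b\in\R^d:u(b)\lambda=\lambda\}.
\]
This is a closed subgroup of $\R^d$, and $S(a_t\lambda)=e^{nt}S(\lambda)$.

\begin{lemma}\label{lem: unipotent}
We have $S(\Psi)\ne\{0\}$ almost everywhere.
\end{lemma}

\begin{proof}
Suppose that the set $N=\{S(\Psi)=\{0\}\}$ has positive measure, and let $\rho$ be the
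normalized restriction of $\widetilde\nu$ to $N$. Then $\rho$ is $a_t$-invariant. It satisfies
(C1), since $N$ is defined in terms of $\Psi$.

Fix a small $\vre>0$, depending only on $n$ and on the constant $c$ of Proposition
\ref{prop: tubes}. By Lusin's theorem there is a compact set $Z\subset N$ with
$\rho(Z)>1-\vre^2$ on which $\Psi$ is continuous. Let $\cK$ be its projection to $\XX_n$.

We claim that there are a symmetric neighborhood $\mathcal O$ of the identity in $\SL_n(\A)$,
and a finite partition of $\Omega$ into cells, with the following property.
\begin{itemize}
\item[($**$)] Let $(x,\omega),(x',\omega')\in Z$ have the same value of $\Psi$, and let
$\omega,\omega'$ lie in the same cell. If $x'=h'u(b)hx$ with $h,h'\in\mathcal O$, then
$|b|\notin[1,e^n]$.
\end{itemize}
Otherwise, shrink $\mathcal O$ and the cells and pass to a limit. We obtain $b\ne0$ and points
$(x,\omega)$ and $(u(b)x,\omega)$ of $Z$ with the same value $\lambda$ of $\Psi$. By (C2),
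$u(b)\lambda=\lambda$. This contradicts $Z\subset N$, and proves the claim.

Let $P\subset\SL_n(\R)$ be the group of matrices whose upper right $d\times1$ block vanishes.
For $t\ge0$, conjugation by $a_t$ multiplies the lower left block of an element of $P$ by
$e^{-nt}$, and fixes the diagonal blocks. So we can choose an open neighborhood
$W\subset\mathcal O$ of the identity in $P\times\SL_n(\A_f)$ with $a_tWa_{-t}\subset W$ for $t\ge0$. We also
arrange that the real components of elements of $W$, and their inverses, have norm at most
$\frac54$. Cover $Z$ by finitely many \emph{boxes}, each of which is the product of a cell with
an open set
\[
\{hu(b)x_0:\ h\in W,\ |b|<1\}.
\]

Let $T\in\mathscr T$ be large. Call an integer $k\in[1,2T+1]$ \emph{bad} for $(x,\omega)$ if
$(a_kx,\omega)\notin Z$. Let $G$ be the set of $(x,\omega)\in Z$ which have at most $3\vre T$ bad
times, and for which $\pi(a_Tx)$ and $\pi(a_{T+T/(2n^2)}x)$ lie in $\cK$. By invariance and
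Markov's inequality,
\begin{equation}\label{eq: G large}
\rho(G)\ge1-\vre-3\vre^2>\tfrac12 .
\end{equation}

Fix a component $\lambda$, a box, and a set $J$ of at most $3\vre T$ times. Consider the points of
$G$ in this box for which $\Psi=\lambda$ and the set of bad times is $J$. Write each of them as
$x=hu(b)x_0$, and let $B$ be the resulting set of vectors $b$. For two such points and $t\ge0$,
\begin{equation}\label{eq: pair}
a_tx'=(a_th'a_{-t})\,u\bigl(e^{nt}(b'-b)\bigr)\,(a_tha_{-t})^{-1}\,a_tx ,
\end{equation}
and after applying $a_t$ both points have component $a_t\lambda$. If $k\in[1,2T+1]$ is an integer
outside $J$, then ($**$) gives
\[
|b'-b|\notin[e^{-nk},e^{-n(k-1)}].
\]
So for such $k$, a subset of $B$ of diameter at most $e^{-n(k-1)}$ has diameter at most
$e^{-nk}$. For $k\in J$, it can be split into $C=C(n)$ subsets of diameter at most $e^{-nk}$.
Therefore $B$ splits into at most $C^{1+3\vre T}$ pieces of diameter at most $e^{-2nT}$.

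Apply \eqref{eq: pair} with $t=T$ to two points of one piece. The element carrying $a_Tx$ to
$a_Tx'$ has a real component whose off-diagonal blocks are $O(e^{-nT})$, and this component
lies in $\mathcal G_T$. So $a_T$ maps each piece into a $T$-tube centered at one of its own
points. This tube is $\cK$-regular by the definition of $G$.

The number of boxes does not depend on $T$. The number of sets $J$ is at most
$e^{\phi(\vre)T}$, where $\phi(\vre)\to0$ as $\vre\to0$. So if $\vre$ is small enough and $T$ is large,
then for each $\lambda$ there is a union $\cU$ of at most $e^{cT}$ $\cK$-regular $T$-tubes such that
\[
(x,\omega)\in G\ \text{ and }\ \Psi(x,\omega)=\lambda\quad\Longrightarrow\quad a_Tx\in\cU .
\]
By (C1), the conditional measure of $G$ given $\Psi=\lambda$ is at most $(a_T\lambda)(\cU)$. By (C2),
$a_T\lambda$ is a component, so this is at most $\frac12$ by (C3). Integrating over $\lambda$
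contradicts \eqref{eq: G large}.
\end{proof}

\subsection{Excluding rational structures}
Call a lattice $\Lam$ \emph{irrational} if
\begin{enumerate}[(i)]
\item no $\Lam$-rational subspace other than $0$ and $\R^n$ is invariant under $\Pi$, and
\item every $\Lam$-rational matrix commuting with $\Pi$ is scalar.
\end{enumerate}

\begin{lemma}\label{lem: irrational}
The lattice $\pi(x)$ is irrational for $\nu$-a.e.\ $x$.
\end{lemma}

\begin{proof}
A $\Pi$-invariant subspace of dimension $j$, with $0<j<n$, is $a_t$-invariant, and $a_t$ multiplies
its volume by $e^{jt}$ or by $e^{(j-n)t}$. If it is rational, the trajectory diverges in one
direction of time. So (i) holds a.e.\ by Poincar\'e recurrence.

Assume (i), and let $E$ be the algebra of $\Lam$-rational matrices commuting with $\Pi$. Kernels of
elements of $E$ are rational and $\Pi$-invariant, so $E$ is a division algebra. Its action on
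$\R e_n$ embeds it in $\R$. Hence it is a number field, of degree at most $n$.

Let $Y_D$ be the set of $x$ satisfying (i) for which $E\ne\Q$ and the order
$\{\gamma\in E:\gamma\Lam\subset\Lam\}$ has discriminant at most $D$ in absolute value. We must show that
$\nu(Y_D)=0$ for each $D$. For every $z$, the measure $\nu$ is an average of measures
$\cH_z\delta_x$. So it is enough to show that
\[
\sup_x\cH_z\delta_x(Y_D)\to0\qquad(z\to\infty).
\]

Condition (i) and the algebra $E$ are the same for all the points $H_mx$. We may thus assume
that $E$ is one of the finitely many fields of degree between $2$ and $n$ with $|D_E|\le D$. Let
$\mathcal O_E$ be its ring of integers, and let $q>D$ be rootless for $E$. If $H_mx\in Y_D$, then
$\Lam_m\otimes\Z_q$ is an $\mathcal O_E$-module. This condition depends only on $v_q(m)$. It cannot hold
both for $v_q(m)=0$ and for $v_q(m)=1$, since the quotient would be an $\mathcal O_E$-module with $q$
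elements. Therefore
\[
\cH_z\delta_x(Y_D)\le\prod_{\substack{D<q\le z\\ q\text{ rootless}}}
\bigl(1-q^{-\sigma}(1-q^{-\sigma})\bigr).
\]
This tends to zero, because $\sigma\le1$ and the rootless primes have positive lower density.
\end{proof}

\begin{lemma}\label{lem: lie}
Let $\Lam$ be irrational, and let $\mathfrak g\subset M_n(\R)$ be a $\Lam$-rational Lie subalgebra
containing $\Pi$. Then $\mathfrak g\supset\mathfrak{sl}_n(\R)$.
\end{lemma}

\begin{proof}
By (i) and (ii), the rational points of $\mathfrak g$ act irreducibly on $\Q\Lam$, with commutant $\Q$.
By the Jacobson density theorem they generate $\End(\Q\Lam)$ as an associative algebra. So
$\mathfrak g$ acts irreducibly on $\R^n$ and on its dual.

Since $\mathfrak g$ is invariant under $\operatorname{ad}\Pi$, it is the sum of its upper right, block
diagonal and lower left parts. Put $X_b=u(b)-I$ and $B=\{b:X_b\in\mathfrak g\}$. The bracket of a
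block diagonal element $\diag(A_0,a_0)\in\mathfrak g$ with $X_b$ is $X_{(A_0-a_0)b}$. Hence each of the
three parts preserves $B\oplus\R e_n$, and irreducibility gives $B=\R^d$. By transposition,
$\mathfrak g$ also contains the whole lower left block. These two blocks generate
$\mathfrak{sl}_n(\R)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: rigidity}(a)}\label{subsec: end}
Let $S^0$ be the identity component of $S=S(\Psi)$. The distance from $S^0$ to
$S\smallsetminus S^0$ lies in $(0,\infty]$, and the flow multiplies it by $e^{nt}$. By Poincar\'e
recurrence it is infinite a.e. Together with Lemma \ref{lem: unipotent}, this shows that
$S(\Psi)$ is a.e.\ a nonzero subspace, which is constant along trajectories. Choose a unit vector
$b=b(\Psi)$ in it, as a measurable function of the subspace.

Let $\mathfrak h(x,\omega)$ be the smallest $\pi(x)$-rational Lie subalgebra of $\mathfrak{sl}_n(\R)$
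containing $X_b$. Since $\Ad(a_t)X_b=e^{nt}X_b$, we have
\[
\mathfrak h(a_tx,\omega)=\Ad(a_t)\,\mathfrak h(x,\omega).
\]
Every orbit of $\Ad(a_t)$ in a Grassmannian converges, as $t\to\infty$, to a fixed point. By
Poincar\'e recurrence, $\mathfrak h$ is a.e.\ fixed by $\Ad(a_t)$. The flow is generated by $I-n\Pi$, so
the normalizer of $\mathfrak h$ in $M_n(\R)$ is a rational subalgebra containing $\Pi$. By Lemmas
\ref{lem: irrational} and \ref{lem: lie}, $\mathfrak h$ is a.e.\ a nonzero ideal of
$\mathfrak{sl}_n(\R)$. Thus $\mathfrak h=\mathfrak{sl}_n(\R)$ a.e.

Let $\Gamma\subset\SL_n(\Z)$ be a principal congruence subgroup. By Ratner's theorem \cite{Ra}, the
orbit of any point $g\Gamma\in\SL_n(\R)/\Gamma$ under $\{u(sb):s\in\R\}$ equidistributes in a closed
orbit, of finite volume, of a connected group containing $\{u(sb)\}$. The Lie algebra of this
group is $g\Z^n$-rational \cite{Sh}. So when $\mathfrak h=\mathfrak{sl}_n(\R)$, the orbit equidistributes
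in the whole space. As $X$ is the inverse limit of the spaces $\SL_n(\R)/\Gamma$, the orbit
$\{u(sb)x\}$ then equidistributes in $X$.

By (C1), a.e.\ component $\lambda$ is thus invariant under a one-parameter group for which
$\lambda$-a.e.\ orbit equidistributes with respect to $\haar$. So $\lambda=\haar$, and hence
$\nu=\haar$ after our rescaling. \qed

\section{Non-escape of mass}\label{sec: escape}

In this section $0<\sigma<1$. For $x\in X$ and a $\pi(x)$-rational subspace $V$, let $\cov_x(V)$ be the
covolume of $\pi(x)\cap V$ in $V$, with $\cov_x(0)=1$. The function
\[
\alpha(x)=\max_V\bigl(-\log\cov_x(V)\bigr)\ge0
\]
has compact sublevel sets, by Mahler's criterion. By \eqref{eq: sublattice},
\begin{equation}\label{eq: covolume}
\log\cov_{H_mx}(V)=\log\cov_x(V)+\log[\Lam\cap V:\Lam_m\cap V]-\frac{\dim V}n\log m .
\end{equation}
In particular $|\alpha(H_mx)-\alpha(x)|\le\log m$.

A prime $p$ increases the covolume of a proper subspace $V$, unless $p$ divides $\ell_x(v)$ for all
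$v\in\Lam\cap V$. The next lemma uses invariance under the flow to show that this exception is
rare. Fix $C_n$ such that every lattice of rank between $1$ and $n$ and of covolume at most one
has a nonzero vector of length at most $C_n$.

\begin{lemma}\label{lem: rare}
Let $\mu$ be an $a_t$-invariant probability measure on $X$, let $2\le D\le z$, and let
$E\subset\{\alpha\le D\}$ be a Borel set. For $x\in E$ let $v(x)\in\pi(x)$ be a Borel choice of a nonzero
vector of length at most $C_n$. If $p$ is a random prime from $(z,2z]$, then
\[
\int_E\Pr\bigl(p\mid\ell_x(v(x))\bigr)\,d\mu(x)\ll(D/z)^{1/n^2}.
\]
\end{lemma}

\begin{proof}
Put $R=\lfloor(z/D)^{1/n}\rfloor$ and $L_j=DR^j$. Fix $x$, and let $\Lam=\pi(x)$. Put
$\mathcal E=\{t:a_tx\in E\}$, and for $t\in\mathcal E$ let $v_t=a_{-t}v(a_tx)\in\Lam$.

We claim that for every rational $V$ of dimension $j<n$ and every interval $I$ of length $L_j$,
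\begin{equation}\label{eq: subspace}
\operatorname{Leb}\{t\in I\cap\mathcal E:\ v_t\in V\}\ll L_j/R .
\end{equation}
For $j=0$ the set is empty. For $j\ge1$, split $I$ into $R$ intervals $I'$ of length $L_{j-1}$. If the
vectors $v_t\in V$ with $t\in I'\cap\mathcal E$ do not span $V$, then by induction $I'$ contributes
$O(L_{j-1}/R)$. If they span $V$, then for any $t\in I'\cap\mathcal E$,
\[
-D\le\log\cov_{a_tx}(a_tV)\le O(L_{j-1}).
\]
Now $\cov_{a_tx}(a_tV)^2=A_1e^{2jt}+A_2e^{2(j-n)t}$ for some constants $A_1,A_2\ge0$. Both exponents
are nonzero, so these inequalities confine $t$ to two intervals of length $O(L_{j-1})$. Thus there
are only $O(1)$ intervals $I'$ of the second kind. This proves \eqref{eq: subspace}.

Let $L=L_{n-1}$, so that $L\le z/R$. Let $t_1,\dots,t_n$ be independent and uniform in $[0,L]$. By
\eqref{eq: subspace} for hyperplanes, the probability that all the $t_i$ lie in $\mathcal E$ and the
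$v_{t_i}$ are linearly dependent is $O(1/R)$.

If the $v_{t_i}$ are independent, they generate a sublattice of $\Lam$ of index $e^{O(L)}$. A prime $p$
dividing all the $\ell_x(v_{t_i})$ must divide this index, since the sublattice then lies in $\Lam_p$.
There are $O(L/\log z)$ such primes in $(z,2z]$, and their total probability is $O(L/z)=O(1/R)$.

Let $\varphi(p)$ be the proportion of $t\in[0,L]$ for which $t\in\mathcal E$ and $p\mid\ell_x(v_t)$. We have
shown that $\mathbb E\,\varphi(p)^n\ll1/R$. By Jensen's inequality,
\[
\mathbb E\,\varphi(p)\ll R^{-1/n}\ll(D/z)^{1/n^2}.
\]
Integrating over $x$ and using the invariance of $\mu$ gives the lemma.
\end{proof}

Put $\eta=\min(\sigma,1-\sigma)/(4n^2)$ and $\tau=1-\sigma-\eta>0$.

\begin{lemma}\label{lem: block}
Let $x$ be a random point of $X$ whose law is $a_t$-invariant. Let $r$ be an independent random
integer, distributed as the part of $m^\sharp$ supported on the primes in $(z,2z]$. Then
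\[
\Pr\bigl(\alpha(H_rx)>z^\tau\bigr)\le\Pr\bigl(\alpha(x)>(2z)^\tau\bigr)+O(z^{-\eta}).
\]
\end{lemma}

\begin{proof}
We may assume that $z$ is large. Write $r=p_1\cdots p_N$, where $p_1,p_2,\dots$ are independent
random primes from $(z,2z]$, and $N$ is an independent Poisson variable of mean
$\bar N\asymp z^{1-\sigma}/\log z$. Put $x_0=x$ and $x_i=H_{p_i}x_{i-1}$. Each $x_i$ has an $a_t$-invariant
law and is independent of $p_{i+1}$.

Let $s=\log2z$. Define the \emph{value} at $x$ of a rational subspace $V$ of dimension $j$ to be
\[
-\log\cov_x(V)-3sj(n-j),
\]
and let $f(x)$ be the largest value. Then $0\le f\le\alpha\le f+n^2s$. Call $V$ \emph{active} if its
value is at least $f(x)-2s$.

There is at most one active subspace in each dimension. Indeed, suppose that $V\ne V'$ are active
and have the same dimension. We have
\[
\cov_x(V\cap V')\cov_x(V+V')\le\cov_x(V)\cov_x(V').
\]
By this and the strict concavity of $j(n-j)$, the values of $V\cap V'$ and $V+V'$ would add up to at
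least $2f(x)-4s+6s$, which is impossible.

If $f(x)>2s$, then each active subspace has dimension $0<j<n$ and covolume less than one. Choose in
it a nonzero lattice vector of length at most $C_n$. Call the step from $x_i$ to $x_{i+1}$
\emph{bad} if $f(x_i)>2s$ and $p_{i+1}$ divides $\ell_{x_i}(v)$ for one of these vectors $v$.

By \eqref{eq: covolume}, each step changes each value by at most $s$. If the step is not bad and
$f(x_i)>2s$, then the value of each active subspace drops by at least $(\log z)/n$, and all other
values end up below $f(x_i)-s$. Thus
\[
f(x_{i+1})\le
\begin{cases}
f(x_i)+s&\text{if the step is bad,}\\
\max\bigl(f(x_i)-(\log z)/n,\ 3s\bigr)&\text{otherwise.}
\end{cases}
\]
If $N_b$ of the first $N$ steps are bad, induction gives
\begin{equation}\label{eq: drift}
f(x_N)\le\max\Bigl(f(x_0)-\frac{(N-N_b)\log z}n,\ 3s\Bigr)+sN_b .
\end{equation}

By Chebyshev's inequality, $\bar N/2\le N\le2\bar N$ outside an event of probability $O(z^{-\eta})$. Let
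$D=z^{1-\sigma/2}$. If $\alpha(x_0)\le(2z)^\tau$, then $\alpha(x_i)\le D$ for all $i\le2\bar N$. Apply Lemma
\ref{lem: rare} to each of the $n-1$ possible dimensions. It shows that the expected number of bad
steps with $i\le2\bar N$ and $\alpha(x_i)\le D$ is $O(\bar Nz^{-2\eta})$. By Markov's inequality, $s$ times this
number is at most $z^\tau/2$, outside an event of probability $O(z^{-\eta})$.

Suppose that $\alpha(x_0)\le(2z)^\tau$ and that neither exceptional event occurs. Then
$(N-N_b)\log z\gg z^{1-\sigma}$, so the maximum in \eqref{eq: drift} equals $3s$. Hence
\[
\alpha(x_N)\le(n^2+3)s+z^\tau/2\le z^\tau .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rigidity}(b)]
Let $x$ have law $\mu_j$, and let $m=m^\flat m^\sharp$ be independent with law $P_y$, where $y=y_j$. Since
the $H_m$ commute, we may apply the factors of $m$ in any order. Each intermediate point has an
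$a_t$-invariant law.

First apply $m^\flat$. We have $\max(0,1-2\sigma)<\tau$. So by tightness and \eqref{eq: flat},
\[
\Pr\bigl(\alpha(H_{m^\flat}x)>y^\tau\bigr)\to0\qquad(j\to\infty).
\]
Fix a large $z_0$. Apply the parts of $m^\sharp$ supported on $(y/2,y]$, then on $(y/4,y/2]$, and so
on, until the left endpoint lies in $[z_0,2z_0)$. By Lemma \ref{lem: block}, the resulting point
satisfies $\alpha\le2z_0$, outside an event of probability $O(z_0^{-\eta})+o(1)$.

The remaining part of $m^\sharp$ is supported on primes up to $2z_0$, and its logarithm has expectation
$O(z_0)$. By Markov's inequality,
\[
\limsup_{j\to\infty}\ \cH_{y_j}\mu_j\{\alpha>z_0^2\}\ll z_0^{-\eta}.
\]
As $z_0$ is arbitrary, every vague accumulation point of $\cH_{y_j}\mu_j$ is a probability measure.
By part (a), it equals $\haar$.
\end{proof}

\section{Concluding the proofs}\label{sec: concluding}

\begin{proof}[Proof of Theorem \ref{thm: orbits}]
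Let $\mathcal F$ be the set of vague accumulation points of $\lambda_{\theta,T}$ as $T\to\infty$. Its elements
are $a_t$-invariant and have mass at most one. If $\lambda_{\theta,T}\to\mu$ along a sequence of times, then
by \eqref{eq: multiple}, $\lambda_{m\theta,T}\to H_m\mu$ along the same sequence, for every $m$. In case (b)
these limits are weak limits, and $\mathcal F$ is a tight family of probability measures.

In case (b), the function $\Phi$ lies between two bounded continuous functions whose integrals are
arbitrarily close. So we may assume that $\Phi$ is continuous, and after subtracting a constant,
that $\haar(\Phi)=0$. In either case put
\[
F_S(x)=\Bigl|\frac1S\int_0^S\Phi(a_tx)\,dt\Bigr|.
\]
This function is bounded and continuous, and in case (a) it has compact support. We have
\[
|\lambda_{m\theta,T}(\Phi)|\le\lambda_{m\theta,T}(F_S)+2S\|\Phi\|_\infty/T .
\]
By dominated convergence in $m$,
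\[
\limsup_{T\to\infty}\sum_mP_y(m)\,|\lambda_{m\theta,T}(\Phi)|\le\sup_{\mu\in\mathcal F}\cH_y\mu(F_S).
\]
By Theorem \ref{thm: rigidity}, the upper limit of the right side as $y\to\infty$ is at most
$\haar(F_S)$. The flow is ergodic on $(X,\haar)$ \cite[\S7]{SW}, so $\haar(F_S)\to0$ as $S\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: constants}]
By Dani's correspondence \cite{Dani}, there is a compact set $\cK_\vre\subset\XX_n$ such that
$c(\theta')>\vre$ implies $a_t\Lam_{\theta'}\in\cK_\vre$ for all large $t$. Choose $\Phi\in C_c(X)$ which equals
$1$ on $\pi^{-1}(\cK_\vre)$ and has $\haar(\Phi)=0$. If $c(m\theta)>\vre$, then $\lambda_{m\theta,T}(\Phi)\to1$ as
$T\to\infty$.

By Theorem \ref{thm: orbits}(a) with $\sigma=1$, we get $P_y\{m:c(m\theta)>\vre\}\to0$. By Mertens' theorem,
$P_y(m)\gg1/(m\log y)$ for $m\le y$. So this set has logarithmic density zero.
\end{proof}

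\begin{proof}[Proof of Theorem \ref{thm: best}]
Write vectors of $\R^n$ as $v=(\bar v,v_n)$. For $x\in X$, call $v\in\pi(x)$ \emph{minimal} if $v_n>0$ and
the only $w\in\pi(x)$ with $\|\bar w\|\le\|\bar v\|$ and $|w_n|\le v_n$ are $0$ and $\pm v$. Put
\[
\Xi(x,v)=\bigl([\pi^v(\pi(x))],\ v_n^{1/d}\bar v,\ \iota_x(v)\bigr).
\]
Both minimality and $\Xi$ are unchanged when $(x,v)$ is replaced by $(a_tx,a_tv)$. For
$x=\widetilde\Lam_\theta$ with $\theta\notin\Q^d$, the minimal vectors are, with finitely many exceptions, the
vectors $u(-\theta)\mathbf v_k$. On these, $\Xi$ takes the values \eqref{eq: triple}. Define
\[
\Phi_f(x)=\sum_{\substack{v\text{ minimal}\\ 1\le v_n<e^d}}f(\Xi(x,v)).
\]

The number of terms in this sum is bounded; this is the temperedness property of \cite[\S9]{SW}.
To check it, let $v$ be the term with the smallest $v_n$. Every other term $v'$ has
$\|\bar v'\|<\|\bar v\|$. If there were too many terms, two of them would differ by a nonzero vector $w$
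with $\|\bar w\|\le\|\bar v\|$ and $|w_n|<1$. This contradicts the minimality of $v$.

By Minkowski's theorem, $\Phi_f(x)$ involves only lattice vectors in a fixed compact set. So $\Phi_f$
is continuous at $x$, unless $\pi(x)$ contains a vector with $v_n\in\{1,e^d\}$, or two vectors
$w\ne\pm v$ with $\|\bar w\|=\|\bar v\|$ or $|w_n|=|v_n|$. These conditions define an $\haar$-null set. Thus
$\Phi_f$ is bounded and a.e.\ continuous.

Each minimal vector contributes to $\Phi_f(a_tx)$ during a time interval of length one. Hence, for
each fixed $\theta'\notin\Q^d$ and with $Q=e^{dT}$,
\begin{equation}\label{eq: sum and integral}
\frac1T\,N(\theta',Q)\,\mu_{\theta',Q}(f)=\lambda_{\theta',T}(\Phi_f)+o(1)\qquad(T\to\infty).
\end{equation}
For a.e.\ $\theta'$ we have $\lambda_{\theta',T}\to\haar$ \cite[\S12]{SW}. Comparing
\eqref{eq: sum and integral} with \eqref{eq: typical} gives
\[
\haar(\Phi_1)=d\kappa>0,\qquad\haar(\Phi_f)=d\kappa\,\mu_{\rm best}(f).
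\]
A vector $\theta$ with no escape of mass is not in $\Q^d$. So \eqref{eq: sum and integral} holds for
$\theta'=m\theta$, for every $m$. For fixed $y$, the error terms tend to zero in $P_y$-probability. The
theorem now follows from Theorem \ref{thm: orbits}(b), applied to $\Phi_f$ and to $\Phi_1$, and from
Markov's inequality.
\end{proof}

\begin{remark}\label{rem: blocks}
In this proof, $f(\Xi(x,v))$ may be replaced by any bounded function of $(x,v)$ which is invariant
under the flow and, for a.e.\ $x$, continuous at $(x,v)$ for each minimal $v$. For a.e.\ $x$ the
minimal vectors following $v$ vary continuously with $x$, and the linear relations among them are
locally constant. So the conclusion of Theorem \ref{thm: best} also holds for the frequency of any
given pattern of linear relations among a fixed number of consecutive best approximations. For
$d=1$ these patterns are the blocks of partial quotients, and their typical frequencies are given
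by the Gauss--Kuzmin law.
\end{remark}

\begin{thebibliography}{BBEK}

\bibitem[AG]{AG} M. Aka and S. Gonen Cohen, \emph{Equidistribution of Hecke neighbours and
continued fraction patterns}, arXiv:2611.15558.

\bibitem[AS]{AS} M. Aka and U. Shapira, \emph{On the evolution of continued fractions in a fixed
quadratic field}, J. Anal. Math. 134 (2018), 335--397.

\bibitem[BBEK]{BBEK} D. Badziahin, Y. Bugeaud, M. Einsiedler and D. Kleinbock, \emph{On the
complexity of a putative counterexample to the $p$-adic Littlewood conjecture}, Compos. Math. 151
(2015).

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on finite volume homogeneous
spaces}, Invent. Math. 187 (2012).

\bibitem[BL]{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math.
Phys. 233 (2003).

\bibitem[Bu]{Bu} Y. Bugeaud, \emph{On the multiples of a badly approximable vector}, Acta Arith.
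168 (2015), 71--81.

\bibitem[CC]{CC} Y. Cheung and N. Chevallier, \emph{L\'evy--Khintchin theorem for best
simultaneous Diophantine approximations}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[Dan]{Dani} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and
Diophantine approximation}, J. Reine Angew. Math. 359 (1985).

\bibitem[Dav]{Dav} H. Davenport, \emph{Multiplicative number theory}, 3rd ed., Springer, 2000.

\bibitem[EF]{EF} M. Einsiedler and A. Fish, \emph{Rigidity of measures invariant under the action
of a multiplicative semigroup of polynomial growth on $\mathbb T$}, Ergodic Theory Dynam. Systems
30 (2010).

\bibitem[EFS]{EFS} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine approximations on
fractals}, Geom. Funct. Anal. 21 (2011).

\bibitem[EKL]{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant measures and the
set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006), 513--560.

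\bibitem[EM]{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite
volume homogeneous manifolds}, in: Random walks and geometry, de Gruyter, 2004.

\bibitem[KS]{KS} A. Katok and R. Spatzier, \emph{Invariant measures for higher-rank hyperbolic
abelian actions}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[L1]{L1} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique
ergodicity}, Ann. of Math. 163 (2006), 165--219.

\bibitem[L2]{L2} E. Lindenstrauss, \emph{Adelic dynamics and arithmetic quantum unique
ergodicity}, in: Current developments in mathematics 2004, Int. Press, 2006, 111--139.

\bibitem[Mo]{Mo} S. Mozes, \emph{Epimorphic subgroups and invariant measures}, Ergodic Theory
Dynam. Systems 15 (1995).

\bibitem[Ra]{Ra} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of
unipotent flows}, Duke Math. J. 63 (1991).

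\bibitem[Sh]{Sh} N. A. Shah, \emph{Uniformly distributed orbits of certain flows on homogeneous
spaces}, Math. Ann. 289 (1991).

\bibitem[SW]{SW} U. Shapira and B. Weiss, \emph{Geometric and arithmetic aspects of approximation
vectors}, arXiv:2206.05329.

\bibitem[SZ]{SZ} U. Shapira and C. Zheng, \emph{Translates of $S$-arithmetic periodic orbits and
applications}, arXiv:2107.05017.

\bibitem[St]{St} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent.
Math. 23 (1974).

\bibitem[TZ]{TZ} J. Thorner and A. Zaman, \emph{A unified and improved Chebotarev density
theorem}, Algebra Number Theory 13 (2019).

\end{thebibliography}

\end{document}
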